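\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{shearer}{Shearer's Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\eps}{\varepsilon}

\title{Triangle-free graphs beyond Shearer's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a triangle-free graph with $n$ vertices and average degree $d$.
Shearer (1983) proved that $G$ has an independent set of size at least $(\log d-1+o(1))\frac nd$ as $d\to\infty$, and later refinements have affected only the bounded term.

We prove that $G$ has an independent set of size at least $\bigl(\log d+(\frac14-o(1))\log\log d\bigr)\frac nd$.
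This improves the second-order term in Shearer's upper bound on the Ramsey number $R(3,k)$.
The proof starts with a sample from the hard-core model, extends it greedily, and then exchanges single vertices for pairs.
It rests on the fact that, in every triangle-free graph, the vertices left uncovered by the sample induce a graph in which large codegrees are rare.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent
For a graph $G=(V,E)$, let $\mathcal I(G)$ be the family of its independent sets, $\alpha(G)$ the largest size of such a set, and $e(G)$ the number of edges.
We write $N(v)$ for the neighbourhood of a vertex $v$ and $\deg(v)$ for its degree, adding a subscript when the graph needs to be named.
The \emph{codegree} of two vertices is their number of common neighbours.
Logarithms are natural.

This paper concerns the following question:
\begin{quote}
\emph{Must a triangle-free graph have a larger independent set than the one guaranteed by the random greedy algorithm?}
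\end{quote}

Ajtai, Koml\'os and Szemer\'edi~\cite{AKS80,AKS81} proved that a triangle-free graph with $n$ vertices and average degree $d$ has $\alpha(G)=\Omega(\frac{\log d}{d}n)$.
Shearer's analysis of a greedy procedure then gave the following.

\begin{shearer}[\cite{She83}]\mbox{}\\*
If $G$ is a triangle-free graph with $n$ vertices and average degree at most $d$, where $d>1$, then
\[\alpha(G)\ge\frac{d\log d-d+1}{(d-1)^2}\,n=(\log d-1+o(1))\frac nd .\]
\end{shearer}

\noindent
Shearer later refined this slightly~\cite{She91}, and Lauer and Wormald~\cite{LaWo07} analysed the random greedy algorithm on regular graphs of large girth.
Both results again have the form $(\log d+O(1))\frac nd$.
Shearer's Theorem has been extended in many directions, but to our knowledge the term $O(1)$ has never been replaced by one tending to infinity; see~\cite{Dav26,MaSt25,Mor26} for recent accounts.

Buys, van den Heuvel and Kang~\cite{BHK25} adapted Shearer's induction to obtain a very precise lower bound on the independence polynomial.
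They noted that their formula, if valid at large fugacity, would give $\alpha(G)\ge\frac{\log d-\log 2}{d-2}n$, and left open whether this bound holds for large $d$.
They also observed that no bound on the average size of an independent set can even match Shearer's Theorem, since in the random graph that average is about $(\log d-\log\log d)\frac nd$.
Our main result confirms the former bound with room to spare.

\begin{theorem}\label{thm:main}\mbox{}\\*
If $G$ is a triangle-free graph with $n$ vertices and average degree at most $d$, then
\[\alpha(G)\ge\Bigl(\log d+\bigl(\tfrac14-o(1)\bigr)\log\log d\Bigr)\frac nd\quad\text{as $d\to\infty$}.\]
\end{theorem}

\noindent
A triangle-free graph with $\alpha(G)<k$ has maximum degree less than $k$.
Taking $d=k$ therefore improves on Shearer's bound $R(3,k)\le k^2/(\log k-O(1))$.

\begin{corollary}\label{cor:ramsey}\mbox{}\\*
As $k\to\infty$, we have $R(3,k)\le\dfrac{k^2}{\log k+(\frac14-o(1))\log\log k}$.
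\end{corollary}

The improvement is in the second-order term, and we do not change the leading constant.
Random graphs have $\alpha(G)=(2+o(1))\frac{\log d}{d}n$, the best lower bound on $R(3,k)$ is $(\frac12+o(1))k^2/\log k$, due to Hefty, Horn, King and Pfender~\cite{HHKP25}, and both factors of $2$ remain open.
The order of the new term is nonetheless a natural one.
By~\cite{BST10,BrWi04}, the reconstruction threshold of the hard-core model on the $d$-regular tree lies at density $(\log d+(1+o(1))\log\log d)/d$.
This is where the independent sets of a random regular graph are predicted to split into distant clusters.
Theorem~\ref{thm:main} covers a quarter of the distance from Shearer's bound to that threshold, in every triangle-free graph.

\subsection*{The hard-core model}\mbox{}\\
In the \emph{hard-core model at fugacity $\lambda>0$}, a random set $\bI$ takes each value $I\in\mathcal I(G)$ with probability $\lambda^{|I|}/Z_G(\lambda)$, where $Z_G(\lambda)=\sum_{I\in\mathcal I(G)}\lambda^{|I|}$.
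A vertex is \emph{uncovered} by $I$ if it is not in $I$ and has no neighbour in $I$.
Let $U(I)$ be the set of uncovered vertices, and let $F(I)=G[U(I)]$ be the \emph{uncovered graph}.

We need two elementary facts.
Adding $k$ vertices to an independent set multiplies its weight by $\lambda^k$, so every function $\phi$ satisfies
\begin{equation}\label{eq:switch}
\E\sum_{S\subseteq\bI,\ |S|=k}\phi(\bI\setminus S,S)=\lambda^k\,\E\sum_{S\in\mathcal I(F(\bI)),\ |S|=k}\phi(\bI,S).
\end{equation}
In particular $\E|\bI|=\lambda\E|U(\bI)|$.
Next let $G$ be triangle-free and fix a vertex $u$.
The map $(I,S)\mapsto I\cup S$, defined for $u\in U(I)$ and $S\subseteq N_{F(I)}(u)$, is an injection into $\mathcal I(G)$.
Hence
\begin{equation}\label{eq:tail}
\E\bigl[\mathbf 1_{u\in U(\bI)}\,(1+\lambda)^{\deg_{F(\bI)}(u)}\bigr]\le1 .
\end{equation}

Our independent set is built in three steps, whose sizes we give in units of $n/d$.
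A hard-core sample $\bI$ at a small constant fugacity has size about $\log d-\log\log d$.
A greedy process in $F(\bI)$ adds about $\log\log d$, which essentially recovers Shearer's bound.
We stop this process a little early, so that many $v\in\bI$ still have many neighbours that are blocked by $v$ alone.
Any two of these neighbours are non-adjacent, so they can replace $v$.
The last step makes about $\frac14\log\log d$ such exchanges at once.

The difficulty is that the graph of conflicts between exchanges is not triangle-free.
Its triangles come from cycles of length $5$, $7$ and $9$ in $G$, about which we assume nothing.
We control them by showing that the hard-core model itself suppresses large codegrees (Lemma~\ref{lem:structure}).

\section{Proof}\label{sec:proof}

\noindent
We first prove Theorem~\ref{thm:main} for graphs of maximum degree at most $d$, as Theorem~\ref{thm:max} below.
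Until then, $G$ is a triangle-free graph with $n$ vertices and maximum degree at most $d$.
We fix $\eps\in(0,\frac1{100})$ and put
\[\ell=\log d,\qquad\lambda=\eps,\qquad D=\frac{(1+\eps)\ell}{\log(1+\lambda)},\qquad s=D^\eps,\qquad\theta=\frac{s^4}{D}.\]
We take $d$ sufficiently large.
Asymptotic notation refers to $d\to\infty$ with $\eps$ fixed, and is uniform in $G$.
Unless stated otherwise, $\bI$ is drawn at fugacity $\lambda$, and we write
\[\nu=\E|U(\bI)|/D .\]

\subsection*{The uncovered graph}\mbox{}\\
We begin with the size of $\bI$.
Davies, Jenssen, Perkins and Roberts~\cite{DJPR18} proved that at every fugacity $\mu>0$ we have
\begin{equation}\label{eq:djpr}
\E_\mu|\bI|\ge\frac{\mu}{1+\mu}\cdot\frac{W(d\log(1+\mu))}{d\log(1+\mu)}\,n,
\end{equation}
where $W$ is the Lambert function, the inverse of $x\mapsto xe^x$.
At constant fugacity this loses a constant factor, which we cannot afford.
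We therefore use it at $\mu=1/\ell$, and continue from there with a variance inequality that goes back to Ginibre~\cite{Gin67}.

\begin{lemma}\label{lem:size}\mbox{}\\*
We have $\E|\bI|\ge(\ell-(1+3\eps)\log\ell)\frac nd$ and $\nu\ge(1-2\eps)\frac nd$.
\end{lemma}

\begin{proof}
Let $x(\mu)=\frac dn\E_\mu|\bI|$, so that $\mu x'(\mu)=\frac dn\operatorname{Var}_\mu|\bI|\ge0$.
Since $W(y)\ge\log y-\log\log y$ for $y\ge e$, inequality~\eqref{eq:djpr} gives $x(1/\ell)\ge\ell-2\log\ell-O(1)$.

Now work at a fugacity $\mu\in[1/\ell,\lambda]$.
Write $K=|\bI|$, $U=U(\bI)$, $F=F(\bI)$ and $\bar y=2\E e(F)/\E|U|$.
Summing~\eqref{eq:tail} over $u$ and using Jensen's inequality gives
\[(1+\mu)^{\bar y}\le n/\E|U|=\mu d/x(\mu)\le d,\]
and so $\mu\bar y\le(1+\mu)\ell$.
Three applications of~\eqref{eq:switch} with $k=1$ give
\[\E K=\mu\E|U|,\qquad\E[K(K-1)]=\mu\E[K|U|],\qquad\E[K|U|]=\mu\E\bigl[|U|^2-|U|-2e(F)\bigr].\]
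Thus $Q=K-\mu|U|$ satisfies $\E Q=0$, $\E[QK]=\E K$ and $\E Q^2=(1+\mu+\mu\bar y)\E K$.
By the Cauchy--Schwarz inequality, $\operatorname{Var}K\ge(\E K)^2/\E Q^2$, and hence
\[\mu x'(\mu)\ge\frac{x(\mu)}{(1+\mu)(1+\ell)}\ge1-2\eps .\]
Integrating yields $x(\lambda)\ge x(1/\ell)+(1-2\eps)\log(\lambda\ell)$, which proves the first assertion.
The second follows from $\nu=\E|\bI|/(\lambda D)$.
\end{proof}

Call two distinct vertices of a graph $F$ \emph{linked} if their codegree in $F$ exceeds $s$.
A vertex $u$ is \emph{good} in $F$ if $\deg_F(u)\le D$ and each $a\in N_F(u)$ has at most $s$ neighbours that are linked to $u$.
Otherwise $u$ is \emph{bad}.
A good vertex $u$ starts at most $Ds$ paths of length two that end at a vertex linked to $u$.
As $D/s>s$, it follows that
\begin{equation}\label{eq:twins}
\text{a good vertex has codegree at least $D/s$ with at most $s^2$ other vertices.}
\end{equation}

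The next lemma is the key step.
If a vertex linked to $u$ is occupied, then removing it uncovers more than $s$ neighbours of $u$.
By~\eqref{eq:tail} this is worth a factor exponential in $s$, whereas specifying the removed vertex typically costs only a factor polynomial in $D$.

\begin{lemma}\label{lem:structure}\mbox{}\\*
The expected number of connected subgraphs of $F(\bI)$ that have at most nine vertices and contain a bad vertex of $F(\bI)$ is $o(\nu)$.
\end{lemma}

\begin{proof}
Let $r=D/\sqrt s$.
Call $u$ \emph{fragile} for $I$ if $u\in U(I)$ and there is $R\subseteq I$ with $|R|\le r$ such that $u$ has degree more than $5D$ in $F(I\setminus R)$.
We first show that each vertex $u$ satisfies
\begin{equation}\label{eq:fragile}
\Pr(u\text{ is fragile for }\bI)\le d^{-4}.
\end{equation}
Suppose $u$ is fragile for $I$.
Take a minimal such $R$, and put $I_0=I\setminus R$ and $F_0=F(I_0)$.
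Let $m>5D$ be the largest degree in $F_0$ among $u$ and its neighbours in $F_0$.
By minimality, each vertex of $R$ has a neighbour in $N_{F_0}(u)$.
So $R$ lies among the at most $m^2$ vertices at distance two from $u$ in $F_0$, and there are at most $(1+m^2)^r$ possibilities for $R$ given $I_0$.
By~\eqref{eq:tail} and a union bound over $u$ and its neighbours in $G$, the sets $I_0$ with a given value of $m$ have total probability at most $(d+1)(1+\lambda)^{-m}$.
Also $\Pr(\bI=I)\le\Pr(\bI=I_0)$.
The probability in~\eqref{eq:fragile} is therefore at most
\[(d+1)\sum_{m>5D}(1+m^2)^r(1+\lambda)^{-m}\le d^{1-5(1+\eps)+o(1)},\]
since $r\log(1+m^2)=o(m)$ uniformly for $m>5D$, and $(1+\lambda)^D=d^{1+\eps}$.
This proves~\eqref{eq:fragile}.

Let $k=\lceil12/\eps\rceil$.
For an ordered pair $(u,a)$ of adjacent vertices of $F(\bI)$, let $q(u,a)$ be the number of neighbours of $a$ that are linked to $u$ in $F(\bI)$.
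Any $k$ such neighbours form, together with $u$, an independent set, because they all lie in $N(a)$.
So~\eqref{eq:switch} gives
\begin{equation}\label{eq:moment}
\lambda^k\,\E\sum_{(u,a)}\binom{q(u,a)}{k}=\E\sum_{u\in U(\bI)}|C_u(\bI)| .
\end{equation}
Here $C_u(I)$ is the set of $a\in N(u)$ such that $S_a=N(a)\cap I$ has exactly $k$ elements, all linked to $u$ in $F(I\setminus S_a)$.

We claim that $|C_u(I)|\le5D$ if $u\in U(I)$ is not fragile.
Start with $R=\varnothing$, and add $S_a$ to $R$ as long as some $a\in C_u(I)$ has $S_a\not\subseteq R$.
In such a step, take $u'\in S_a$ that was not yet in $R$.
More than $s$ common neighbours of $u$ and $u'$ lie in $U(I\setminus S_a)$.
All of them are in $U(I\setminus R)$ after the step, and none was before it.
So each step raises the degree of $u$ in $F(I\setminus R)$ by more than $s$.
As $k\lceil5D/s\rceil\le r$ and $u$ is not fragile, the procedure ends after fewer than $\lceil5D/s\rceil$ steps.
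At that point $C_u(I)\subseteq N_{F(I\setminus R)}(u)$ and $|R|\le r$, which proves the claim.

By the claim and~\eqref{eq:fragile}, the right-hand side of~\eqref{eq:moment} is at most $5D^2\nu+nd^{-3}=O(D^2\nu)$.
Thus the expected number of pairs with $q(u,a)>s$ is $O(D^2s^{-k}\nu)=O(D^{-10}\nu)$.
By~\eqref{eq:tail}, the expected number of vertices of degree more than $D$ in $F(\bI)$ is at most $nd^{-1-\eps}$.
So the expected number of bad vertices is $O(D^{-10}\nu)$.

Each bad vertex lies in $O(D^8)$ connected subgraphs with at most nine vertices, all of degree at most $10D$ in $F(\bI)$.
By~\eqref{eq:tail}, the expected number of vertices of degree more than $10D$ is at most $nd^{-10}$, and each lies in $O(d^8)$ connected subgraphs with at most nine vertices.
Both contributions are $o(\nu)$.
\end{proof}

\subsection*{A greedy process}\mbox{}\\
For the second step we need a greedy process that leaves behind a nearly independent sample of the other vertices.
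We use martingale weights, as in the work of Johansson~\cite{Joh96} and of Martinsson and Steiner~\cite{MaSt25}.
The idea that a weak codegree condition suffices for upper tail bounds is taken from Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS23}.

\begin{lemma}\label{lem:greedy}\mbox{}\\*
Let $H$ be a graph with vertex partition $X\cup A$, in which every vertex has at most $D$ neighbours in $X$.
Call two distinct vertices \emph{twins} if they have at least $D/s$ common neighbours in $X$, and suppose that each vertex of $X$ has at most $s^2$ twins in $X$.
Then there are a random independent set $J\subseteq X$ and a random set $B\subseteq A$, with no edges between them, such that
\begin{enumerate}[\upshape(i)]
\item $\E|J|\ge(1-6\eps)|X|(\log D)/D$;
\item $\Pr(a\in B)\ge(1-o(1))\theta$ for every $a\in A$;
\item $\Pr(S\subseteq B)\le(1+o(1))\theta^{|S|}$ for every $S\subseteq A$ with $|S|\le6$ that contains no pair of twins.
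\end{enumerate}
The error terms are uniform in $H$.
\end{lemma}

\begin{proof}
We run a process in continuous time until $T=\log(1/\theta)/(1+\eps)$.
Note that $T\ge(1-5\eps)\log D$.
Each vertex $v$ has a weight $M_v$, initially $1$.
For a set $C$ of vertices, let $w(C)=\frac1D\sum_{u\in C\cap X}M_u$, and write $w(u)$ for $w(\{u\})$.
The rules are as follows.
\begin{itemize}
\item Each $u\in X$ \emph{fires} at rate $w(u)$, and this sets the weights of all its neighbours to $0$.
\item Between jumps, the weights evolve by $\frac{d}{dt}M_v=w(N(v))M_v$.
\item A vertex $v$ of positive weight is \emph{discarded}, meaning that $M_v$ is set to $0$, when $w(N(v))$ reaches $1+\eps$.
If $v\in X$, it is also discarded when $w(N(v)\cap N(v'))$ reaches $3/s$ for some $v'\in X\setminus\{v\}$ that is not a twin of $v$.
\end{itemize}
The quantities in the last rule start at no more than $1$ and $1/s$ respectively, and they only jump downwards.
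So they respect their thresholds while $M_v>0$.
In particular, we always have $M_v\le e^{(1+\eps)T}=1/\theta$ and $w(u)\le s^{-4}$.

Let $J$ be the set of vertices that fire at least once.
Given the process, put each $a\in A$ into $B$ independently with probability $\theta M_a(T)$.
A weight that is $0$ stays $0$, so $J$ is independent and has no edges to $B$.

Fix a set $C$ and let $Y=w(C)+1/s$.
A firing of $u$ lowers $Y$ by $w(C\cap N(u))$.
The continuous drift of $Y$ is $\sum_{u\in X}w(u)w(C\cap N(u))$, which exactly compensates these jumps.
Moreover,
\begin{align*}
\sum_{u\in X}w(u)\,w(C\cap N(u))^2&=\sum_{v,v'\in C\cap X}w(v)w(v')\,w(N(v)\cap N(v'))\\
&\le\frac3s\,w(C)^2+(1+\eps)\frac{s^2+1}{s^4}\,w(C)\le\frac{5Y^2}{s},
\end{align*}
where the second term accounts for the pairs that are equal or twins.
Let $m=\lceil(\log D)^2\rceil$.
For $0\le z\le Y$ we have $(Y-z)^m-Y^m+mY^{m-1}z\le\frac12m^2Y^{m-2}z^2$, and discards only lower $Y$.
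Hence $e^{-3m^2t/s}Y(t)^m$ is a non-negative supermartingale.
Since $m^2T=o(s)$, the maximal inequality gives
\begin{equation}\label{eq:concentration}
\Pr\Bigl(\sup_{t\le T}Y(t)\ge(1+\tfrac\eps2)Y(0)\Bigr)\le2(1+\tfrac\eps2)^{-m}=D^{-\omega(1)}.
\end{equation}

At most $D^2$ vertices $v'\in X$ have a common neighbour in $X$ with a given $v$.
By~\eqref{eq:concentration} and a union bound, $v$ is discarded with probability $D^{-\omega(1)}$.
Apart from a loss of at most $1/\theta\le D$ on being discarded, $M_v$ is a martingale.
Thus $\E M_v(t)=1-o(1)$ for all $t\le T$, which proves~(ii).

It also follows that each $u\in X$ fires $(1-o(1))T/D$ times in expectation.
Given that it fires, the expected number of its further firings is at most $Ts^{-4}=o(1)$.
So $\Pr(u\in J)\ge(1-o(1))T/D$, which proves~(i).

For~(iii), let $\Pi=\prod_{a\in S}M_a$.
Discards only lower $\Pi$, and the expected rate of change of $\Pi$ from the other two rules is
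\[\Pi\cdot\Bigl(\sum_{a\in S}w(N(a))-w\Bigl(\bigcup_{a\in S}N(a)\Bigr)\Bigr)\le\Pi\sum_{\{a,b\}\subseteq S}w(N(a)\cap N(b)).\]
The last sum has at most $15$ terms, each initially below $1/s$.
Stop if one of them reaches $3/s$.
By~\eqref{eq:concentration} this has probability $D^{-\omega(1)}$, so $\E\Pi(T)\le e^{45T/s}+\theta^{-6}D^{-\omega(1)}=1+o(1)$.
Finally, $\Pr(S\subseteq B)=\theta^{|S|}\E\Pi(T)$.
\end{proof}

\subsection*{Graphs with few triangles}\mbox{}\\
We use the following standard deletion argument twice, to pass from average degree to maximum degree.
Its hypothesis on $n$ will be harmless, since a graph can be replaced by many disjoint copies of itself.

\begin{lemma}\label{lem:clean}\mbox{}\\*
Let $\eta,\beta_0\in(0,1)$, and let $H$ have $n\ge2/\beta_0$ vertices and average degree at most $\Delta$.
Then $H$ has an induced subgraph with $\beta n$ vertices, where $\beta\ge\beta_0/2$, and average degree at most $\beta^{1+2\eta}\Delta$, such that either $\beta\le\beta_0$ or its maximum degree is at most $(1+\eta)\beta^{1+2\eta}\Delta$.
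\end{lemma}

\begin{proof}
While more than $\beta_0n$ vertices remain, delete a vertex whose degree exceeds $1+\eta$ times the current average, if there is one.
A deletion from a graph with $k$ vertices multiplies the number of edges by at most $1-(2+2\eta)/k\le(1-1/k)^{2+2\eta}$.
So at most $\beta^{2+2\eta}e(H)$ edges are left when $\beta n$ vertices remain.
\end{proof}

The maximum degree version of the next lemma follows from a colouring theorem of Hurley and Pirot~\cite{HuPi21}.
For completeness we give a direct proof, in the style of~\cite{DJPR18}.

\begin{lemma}\label{lem:sparse}\mbox{}\\*
Fix $c\in(0,1)$.
If $H$ has $n$ vertices, average degree at most $\Delta$ and at most $n\Delta^{2-c}$ triangles, then $\alpha(H)\ge(c-o(1))\frac{\log\Delta}{\Delta}n$ as $\Delta\to\infty$.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,c/3)$ and apply Lemma~\ref{lem:clean} with $\beta_0=(\log\Delta)^{-1/\eta}$.
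If $\beta\le\beta_0$, then Tur\'an's theorem gives $\alpha(H)\ge\beta n/(1+\beta^{1+2\eta}\Delta)\ge(\log\Delta)^2n/(2\Delta)$, and we are done.
Otherwise, delete also the at most $3n\Delta^{-\eta}$ vertices that lie in more than $\Delta^{2-c+\eta}$ triangles.
This leaves a graph $H'$ with $(1-o(1))\beta n$ vertices and maximum degree at most $\Delta'=(1+\eta)\beta\Delta=\Delta^{1-o(1)}$.

Call an edge of $H'$ \emph{heavy} if it lies in more than $h=\Delta^{1-c+2\eta}$ triangles.
Each vertex meets at most $2\Delta^{1-\eta}$ heavy edges.
In this proof, let $\bI$ be the hard-core sample on $H'$ at fugacity $\mu=\Delta^{c-1-3\eta}$.
Let $u$ be a uniformly random vertex of $H'$, and put $p=\Pr(u\in\bI)$.
We show that $p\Delta'\ge(c-3\eta-o(1))\log\Delta$, which suffices because $\eta$ is arbitrary.
We may assume that $p\Delta'\le\log\Delta$.

Let $\mathcal E$ be the event that $\bI$ contains neither $u$ nor a vertex joined to $u$ by a heavy edge.
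Then $\Pr(\mathcal E)\ge1-p(1+2\Delta^{1-\eta})=1-o(1)$.
Let $L$ be the set of the remaining neighbours of $u$, and condition on $u$ and $\bI\setminus L$.
On $\mathcal E$, the set $\bI\cap L$ is a hard-core sample on a graph of maximum degree at most $h$, with $y$ vertices, say.
It is empty with probability at least $e^{-\mu y}$, and its expected size is at least $\mu y(1+\mu)^{-h-1}=(1-o(1))\mu y$.
As $\E|\bI\cap N(u)|\le p\Delta'$, we get $\E[\mu y\mid\mathcal E]\le(1+o(1))p\Delta'$.
Jensen's inequality now gives
\[\Delta^{-c+3\eta+o(1)}\ge\frac p\mu=\Pr(u\in U(\bI))\ge(1-o(1))\exp\bigl(-(1+o(1))p\Delta'\bigr),\]
as required.
\end{proof}

\subsection*{Two for one}\mbox{}\\
We can now carry out the three steps.

\begin{theorem}\label{thm:max}\mbox{}\\*
Fix $\eps\in(0,\frac1{100})$ and let $d$ be sufficiently large.
If $G$ is a triangle-free graph with $n$ vertices and maximum degree at most $d$, then $\alpha(G)\ge\bigl(\log d+(\frac14-20\eps)\log\log d\bigr)\frac nd$.
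\end{theorem}

\begin{proof}
By Lemma~\ref{lem:size} and $D\ge\ell$, it suffices to show that
\begin{equation}\label{eq:goal}
\alpha(G)\ge\E|\bI|+(\tfrac54-14\eps)\,\nu\log D .
\end{equation}
Let $D_0=\eps D/2$, and let $L$ be the set of vertices of $F(\bI)$ of degree less than $D_0$.
Shearer's Theorem applied to $G[L]$ gives $\alpha(G)\ge\E|\bI|+(1-o(1))\E|L|(\log D)/D_0$.
If $\E|L|\ge\eps D\nu$, this implies~\eqref{eq:goal}.
So assume that $\E|L|<\eps D\nu$.

\medskip\noindent
\emph{The construction.}
Let $X$ be the set of good vertices of $F(\bI)$.
By Lemma~\ref{lem:structure}, $\E|X|=(1-o(1))D\nu$.
For $v\in\bI$, write $F_v=F(\bI\setminus\{v\})$.
A \emph{child} of $v$ is a neighbour of $v$ in $F_v$ that is good in $F_v$.
A child of $v$ has no other neighbour in $\bI$, and we call $v$ its \emph{parent}.
Since $G$ is triangle-free, adjacent children have different parents.
Let $A$ be the set of all children.

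As $X\subseteq V(F_v)$ for every $v\in\bI$, each vertex of $X\cup A$ has at most $D$ neighbours in $X$.
By~\eqref{eq:twins} we may apply Lemma~\ref{lem:greedy} to $G[X\cup A]$, conditionally on $\bI$.
This gives sets $J$ and $B$ with
\begin{equation}\label{eq:J}
\E|J|\ge(1-7\eps)\,\nu\log D .
\end{equation}
To even out the degrees, form $B'\subseteq B$ by keeping each $a\in B$ independently with probability
\[\pi(a)=\min\{1,\,D_0/\deg_{F_v}(a)\},\quad\text{where $v$ is the parent of $a$}.\]
For each $v\in\bI$, choose a maximal family of disjoint pairs of children of $v$ in $B'$, subject to the two members of each pair not being linked in $F_v$.
Let $\Gamma$ be the graph on all the chosen pairs, in which two pairs are adjacent if an edge of $G$ joins them.

Take an independent set of $\Gamma$.
Add the vertices of its pairs to $\bI\cup J$, and remove their parents.
The result is independent in $G$, and each pair has contributed two vertices at the cost of at most one.
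Therefore
\begin{equation}\label{eq:three}
\alpha(G)\ge\E|\bI|+\E|J|+\E\alpha(\Gamma).
\end{equation}
We now count the vertices, edges and triangles of $\Gamma$.
Put $\rho=\theta\lambda D_0=\frac12\eps^2s^4$.

\medskip\noindent
\emph{Vertices.}
Removing the parent by means of~\eqref{eq:switch} gives
\[\E\sum_{a\in A}\pi(a)=\lambda\,\E\sum_{a\in X}\min\{\deg_{F(\bI)}(a),D_0\}\ge\lambda D_0(\E|X|-\E|L|).\]
So $\E|B'|\ge(1-2\eps)\rho D\nu$ by Lemma~\ref{lem:greedy}(ii).
The unpaired children of $v$ in $B'$ are pairwise linked in $F_v$, and they are good there, so there are at most $s+1$ of them.
Since $(s+1)\E|\bI|=(s+1)\lambda D\nu=o(\rho D\nu)$, we obtain
\begin{equation}\label{eq:vertices}
\E|V(\Gamma)|\ge\tfrac12(1-3\eps)\rho D\nu .
\end{equation}

\medskip\noindent
\emph{Edges.}
The chosen pairs are disjoint, so $e(\Gamma)\le e(G[B'])$.
Adjacent vertices have no common neighbour, so they are not twins.
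Lemma~\ref{lem:greedy}(iii) thus gives
\[2\E e(\Gamma)\le(1+o(1))\,\theta^2\,\E\sum_{(a,a')}\pi(a)\pi(a'),\]
where the sum is over ordered pairs of adjacent children.
Let $v,v'$ be the parents of $a,a'$, and put $I_0=\bI\setminus\{v,v'\}$ and $F=F(I_0)$.
Then $vaa'v'$ is an induced path in $F$, and
\[\deg_{F_v}(a)=\deg_F(a)-|N_F(a)\cap N_F(v')| .\]
If $v'$ is not linked to $a$ in $F$, it follows that
\[\pi(a)\le\frac{D_0}{\max\{D_0,\deg_F(a)-s\}}\le\frac{D_0+s}{\deg_F(a)} .\]
The same holds for $a'$ if $v$ is not linked to $a'$.

By~\eqref{eq:switch}, at the cost of a factor $\lambda^2$ we may regard $I_0$ as the hard-core sample and sum over such paths in $F$.
Paths containing a bad vertex of $F$ contribute $o(\nu)$, by Lemma~\ref{lem:structure}.
There are at most $D|U(I_0)|$ ordered pairs $(a,a')$ of adjacent good vertices of $F$.
For each of them, at most $2sD$ choices of $(v,v')$ have $v'$ linked to $a$ or $v$ linked to $a'$, and the other choices contribute at most $(D_0+s)^2$ in total.
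As $2sD+(D_0+s)^2=(1+o(1))D_0^2$, we conclude that
\begin{equation}\label{eq:edges}
2\E e(\Gamma)\le(1+o(1))\rho^2D^2\nu .
\end{equation}

\medskip\noindent
\emph{Triangles.}
Given a triangle of $\Gamma$, choose an edge of $G$ between each two of its pairs.
These three edges do not form a triangle in $G$, so one of the pairs is met in both of its vertices.
The triangle therefore gives rise to a sequence of nine distinct vertices
\[(a,\ a',\ v',\ b',\ a'',\ v'',\ b'',\ b,\ v)\]
with the following properties:
\begin{itemize}
\item $a,b$ are children of $v$, while $a',b'$ are children of $v'$, and $a'',b''$ are children of $v''$;
\item $a'$ is adjacent to $a$, while $a''$ is adjacent to $a'$ or $b'$, and $b$ is adjacent to $a''$ or $b''$;
\item $a$ and $b$ are not linked in $F_v$.
\end{itemize}
Call any sequence with these properties a \emph{circuit}; this notion depends only on $\bI$.
The number of triangles in $\Gamma$ is at most the number of circuits whose six children all lie in $B$.

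For a circuit, put $I_0=\bI\setminus\{v,v',v''\}$ and $F=F(I_0)$.
Its nine vertices induce a connected subgraph of $F$.
Assign to each of the six children the factor $1$ if it has codegree at least $D/s$ in $F$ with an earlier child in the sequence, and the factor $\theta$ otherwise.
Since $X\subseteq V(F)$, no two children with factor $\theta$ are twins.
By Lemma~\ref{lem:greedy}(iii), the probability given $\bI$ that all six lie in $B$ is at most twice the product of the factors.

By~\eqref{eq:switch} and $\lambda\le1$, we may again regard $I_0$ as the hard-core sample and sum this product over sequences in $F$.
Sequences containing a bad vertex of $F$ contribute $o(\nu)$, by Lemma~\ref{lem:structure}.
We sum over the others one vertex at a time, in the order displayed.
The vertex $a$ contributes at most $\theta|U(I_0)|$.
Each of the five later children has at most $2D$ choices, of which at most $5s^2$ have factor $1$, by~\eqref{eq:twins}.
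So each contributes at most $2D\theta+5s^2\le3s^4$.
Each of $v'$ and $v''$ has at most $D$ choices.
Finally, $v$ is a common neighbour of $a$ and $b$ in $F(I_0\cup\{v',v''\})$.
This graph is determined by the earlier choices, and it equals $F_v$, in which $a$ and $b$ are not linked.
So $v$ has at most $s$ choices.
The expected number of triangles in $\Gamma$ is thus
\begin{equation}\label{eq:triangles}
O\bigl(\theta D\nu\cdot s^{20}\cdot D^2\cdot s\bigr)=O(s^{25}D^2\nu).
\end{equation}

\medskip\noindent
\emph{The gain.}
Let $\Delta=2(1+4\eps)\rho D=\Theta(D^{1+4\eps})$, and consider the disjoint union of many independent copies of $\Gamma$.
By~\eqref{eq:vertices}--\eqref{eq:triangles} and the law of large numbers, its average degree is eventually less than $\Delta$.
Its number of triangles per vertex is eventually $O(D^{1+21\eps})$, which is less than $\Delta^{1+17\eps}$.
Apply Lemma~\ref{lem:sparse} with $c=1-17\eps$, and let the number of copies tend to infinity.
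This gives
\[\E\alpha(\Gamma)\ge(1-17\eps-o(1))\frac{\log\Delta}{\Delta}\,\E|V(\Gamma)|\ge(\tfrac14-7\eps)\,\nu\log D .\]
Together with~\eqref{eq:J} and~\eqref{eq:three}, this proves~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Now let $G$ have average degree at most $d$, keep $\ell=\log d$, and fix $c\in(0,\frac14)$.
Apply Lemma~\ref{lem:clean} with $\eta=1/\ell$ and $\beta_0=d^{-1/4}$.
Write $\beta=e^{-b}$ and $d'=\beta^{1+2\eta}d$.
Then $0\le b\le\ell/4+\log2$, and
\[\log d'\ge\ell-b-1,\qquad\frac{\beta n}{d'}=e^{2b/\ell}\,\frac nd .\]
If $b\ge\ell/4$, then Shearer's Theorem gives $\alpha(G)\ge(\frac34\sqrt e-o(1))\ell n/d>1.2\,\ell n/d$, which is more than we need.
Otherwise the subgraph has maximum degree at most $(1+1/\ell)d'$, and Theorem~\ref{thm:max} gives
\[\alpha(G)\ge\frac{e^{2b/\ell}\bigl(\ell-b-1+c\log(\ell/2)\bigr)}{1+1/\ell}\cdot\frac nd\ge\bigl(\ell+c\log\ell-O(1)\bigr)\frac nd,\]
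because $e^{2b/\ell}(\ell-b)\ge(1+2b/\ell)(\ell-b)\ge\ell$.
As $c<\frac14$ was arbitrary, the theorem follows.
\end{proof}

\section{Sharpness}\label{sec:sharpness}

\noindent
We do not claim that Theorem~\ref{thm:main} is best possible.
However, every vertex of the set constructed in Theorem~\ref{thm:max} has at most one neighbour in $\bI$, and for constructions of this kind the order $\log\log d$ cannot be improved.
To show this we use the theorem of Buys, van den Heuvel and Kang~\cite[Thm.~5]{BHK25}: for $\lambda\in[0,2]$, a triangle-free graph $G$ with $n$ vertices and average degree $d$ satisfies
\begin{equation}\label{eq:bhk}
\log Z_G(\lambda)\ge\frac{W(\lambda d)^2+2W(\lambda d)-W(2\lambda)^2-2W(2\lambda)}{2(d-2)}\,n .
\end{equation}

\begin{proposition}\label{prop:sharp}\mbox{}\\*
Fix $\lambda\in(0,2]$ and an integer $j\ge0$.
There is a constant $C$ such that the following holds for all sufficiently large $d$.
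As $n\to\infty$, there are triangle-free graphs with $n$ vertices and average degree $d+o(1)$ in which, with probability $1-o(1)$ over the hard-core sample $\bI$ at fugacity $\lambda$, every independent set whose vertices each have at most $j$ neighbours in $\bI$ has size at most
\[\bigl(\log d+(2j+1)\log\log d+C\bigr)\frac nd .\]
\end{proposition}

\begin{proof}
In this proof $O(1)$ denotes a quantity bounded in terms of $\lambda$ and $j$, and $o(\cdot)$ refers to $n\to\infty$.
The function $\psi(x)=x\log(e\lambda d/x)-\frac12x^2$ has its maximum $\psi^*=x^*+\frac12(x^*)^2$ at $x^*=W(\lambda d)=\ell-\log\ell+O(1)$.
As $\psi''\le-1$, we have $\psi(x)\le\psi^*-\frac12(x-x^*)^2$.
By~\eqref{eq:bhk}, there is a constant $C_0>0$ such that every triangle-free graph of average degree $d+o(1)$ has $\log Z_G(\lambda)\ge(\psi^*-C_0)\frac nd$.

In the binomial random graph $G(n,d/n)$, give each independent set $I$ the weight $\lambda^{|I|}$.
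The expected total weight of those of size $xn/d$ is at most $\exp(\psi(x)\frac nd+o(n))$.
So the sets with $|x-x^*|>C_1$, where $C_1=\sqrt{2C_0+6}$, have expected total weight at most
\begin{equation}\label{eq:small}
\exp\bigl((\psi^*-C_0-3)\tfrac nd+o(n)\bigr).
\end{equation}

Now let $|x-x^*|\le C_1$ and $z=(2j+2)\log\ell$.
Call $I$ \emph{extendable} if there is an independent set of size $\lceil zn/d\rceil$, disjoint from $I$, whose vertices each have at most $j$ neighbours in $I$.
A given vertex outside $I$ has at most $j$ neighbours in $I$ with probability at most $(1+o(1))(1+x)^je^{-x}$.
So the extendable sets of size $xn/d$ have expected total weight at most $\exp(\gamma\frac nd+o(n))$, where
\[\gamma=\psi(x)+z\Bigl(\log\frac{ed}{z}+j\log(1+x)-x\Bigr)-\frac{z^2}{2}\le\psi^*-z(\log z-O(1)).\]
For large $d$, the sum over these $x$ is again at most~\eqref{eq:small}.

By Markov's inequality, with probability $1-o(1)$ these two families together have weight at most $\exp((\psi^*-C_0-1)\frac nd)$.
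Also, $G(n,d/n)$ has average degree $d+o(1)$ with probability $1-o(1)$, and is triangle-free with probability tending to $e^{-d^3/6}>0$.
In a graph with all three properties, with probability $1-o(1)$ the sample $\bI$ has size at most $(x^*+C_1)\frac nd$ and is not extendable.
Every set in the statement then has size at most $(x^*+C_1+z)\frac nd$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\noindent
One round of two-for-one exchanges is enough to pass Shearer's bound in every triangle-free graph.
The constant $\frac14$ arises because two pairs of vertices can conflict in four ways.
Our proof makes no use of the vertices that become available when parents are removed, nor of longer augmenting paths.

A heuristic suggests how far these could lead.
Suppose that an independent set has size $xn/d$, and that the number of neighbours that a vertex has in it is Poisson with mean $x$.
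Then each of its members is the only obstacle for about $de^{-x}$ vertices, and is one of two obstacles for about $xde^{-x}$ vertices.
So alternating paths branch as long as $xde^{-x}>1$, that is, until $x$ is about $\log d+\log\log d$.
This agrees with the reconstruction threshold, and leads us to the following.

\begin{conjecture}\label{conj:one}\mbox{}\\*
If $G$ is a triangle-free graph with $n$ vertices and average degree at most $d$, then
\[\alpha(G)\ge\bigl(\log d+(1-o(1))\log\log d\bigr)\frac nd\quad\text{as $d\to\infty$}.\]
\end{conjecture}

\noindent
The main obstacle to iterating our argument is that Lemma~\ref{lem:structure} relies on the exact hard-core distribution, which is lost after the first round.
A better leading constant would seem to need a different idea, since Rahman and Vir\'ag~\cite{RaVi17} proved that local algorithms cannot achieve one, even on random regular graphs.

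\end{document}
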